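\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ram}{Ram}

\title{A Levin--Przytycki theorem for endomorphisms of $\mathbb P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

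\begin{abstract}
Let $f$ and $g$ be holomorphic endomorphisms of $\PP^k(\C)$ of algebraic degree at least $2$. We call $f$ \emph{special} if the Jacobian of some iterate, computed with respect to a rational pluricanonical form, descends to a factor of dimension less than $k$. For $k=1$ these are the power, Chebyshev, and Latt\`es maps.

If $f$ is not special, we prove that $f$ and $g$ have the same measure of maximal entropy if and only if they have the same preperiodic points, if and only if some iterates $F$ and $G$ satisfy $F\circ G=F\circ F$ and $G\circ F=G\circ G$. The first equivalence also holds for every $f$ with empty exceptional set. We further show that a local map sending the Green current of a non-special endomorphism to a multiple of another Green current is algebraic. This extends theorems of Levin and Levin--Przytycki to all dimensions.

The proofs replace Koebe's theorem by the distortion of volumes along inverse branches.
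\end{abstract}

\maketitle

\section{Introduction}

Two rational maps $f$ and $g$ of degree at least $2$ can share their measure of maximal entropy without sharing an iterate. The work of Levin \cite{Lev90} and Levin--Przytycki \cite{LP97} accounts for all such coincidences. Assume that $f$ is not a Latt\`es map and is not conjugate to a power map or, up to sign, to a Chebyshev polynomial. Then $\mu_f=\mu_g$ if and only if some iterates $F$ of $f$ and $G$ of $g$ satisfy
\begin{equation}\label{eq:LP}
F\circ G=F\circ F\qquad\text{and}\qquad G\circ F=G\circ G;
\end{equation}
see also \cite{Ye15}. In particular, the measure determines the preperiodic points. Local versions, in which a germ of biholomorphism relating the two measures is shown to be algebraic, are due to Dujardin--Favre--Gauthier \cite{DFG23} and Ji--Xie \cite{JX23}. These results depend on the conformality of one-dimensional maps.

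Several parts of this picture are known for endomorphisms of $\PP^k:=\PP^k(\C)$. Yuan and Zhang \cite{YZ} proved that two endomorphisms with the same preperiodic points have the same measure of maximal entropy. Dinh and Sibony \cite{DS02} described the commuting pairs whose degrees are multiplicatively independent, and Kaufmann \cite{Kau18} treated commuting pairs on $\PP^2$. Recently, Y.~Zhang obtained measure rigidity results for regular polynomial endomorphisms \cite{Zha26a} and showed that a general endomorphism has trivial iterated centralizer \cite{Zha26b}. Dujardin \cite{Duj26} studied polynomial automorphisms of $\C^2$ with the same equilibrium measure. To our knowledge, the Levin--Przytycki theorem itself, for arbitrary endomorphisms outside an explicit class, has remained open for all $k\geq2$. We prove it here, together with a local version.

\subsection{Statement of results}
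By an \emph{endomorphism} we mean a holomorphic self-map $f$ of $\PP^k$ of algebraic degree at least $2$. We write $T_f$ for its Green current, $\mu_f=T_f^k$ for its measure of maximal entropy, $J(f)$ for the support of $\mu_f$, and $\Prep(f)$ for its set of preperiodic points.

\begin{defn}\label{d:special}
An endomorphism $f$ is \emph{special} if there exist integers $q,m\geq 1$, a dominant rational map $\pi\colon\PP^k\dashrightarrow Y$ with $\dim Y<k$, a rational self-map $\check f$ of $Y$, a function $c\in\C(Y)$, and a non-zero rational section $\Omega$ of $K_{\PP^k}^{\otimes m}$ such that
\[
\pi\circ f^q=\check f\circ\pi\qquad\text{and}\qquad (f^q)^*\Omega=(c\circ\pi)\,\Omega .
\]
\end{defn}

The variety $Y$ may be a point. For $k=1$, the definition says that $f$ has a parabolic orbifold \cite{DH93}, so we recover exactly the maps excluded above.

\begin{thm}\label{t:main}
Let $f$ be a non-special endomorphism of $\PP^k$. For every endomorphism $g$ of $\PP^k$, the following are equivalent:
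\begin{enumerate}
\item $\mu_f=\mu_g$;
\item $\Prep(f)=\Prep(g)$;
\item some iterates $F$ of $f$ and $G$ of $g$ satisfy \eqref{eq:LP}.
\end{enumerate}
Moreover, there are finitely many endomorphisms $g_1,\dots,g_N$ such that every $g$ with these properties has the form $g_i\circ f^n$ with $n\geq0$.
\end{thm}

The implication (2)$\Rightarrow$(1) is the theorem of Yuan--Zhang and (3)$\Rightarrow$(2) is elementary. What is new is (1)$\Rightarrow$(3) and the finiteness.

The \emph{exceptional set} $E(f)$ is the largest proper algebraic subset $E$ with $f^{-1}(E)=E$. It is empty for $f$ in a dense Zariski open set of endomorphisms of given degree \cite{DS08}. When it is empty, the first equivalence needs no further assumption.

\begin{thm}\label{t:empty}
Let $f$ be an endomorphism of $\PP^k$ with $E(f)=\emptyset$. If $f$ is special, then it is a Latt\`es map. Whether or not $f$ is special, an endomorphism $g$ satisfies $\mu_g=\mu_f$ if and only if $\Prep(g)=\Prep(f)$.
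\end{thm}

Our third result is local.

\begin{thm}\label{t:local}
Let $f$ and $g$ be endomorphisms of $\PP^k$ of algebraic degrees $d$ and $d'$, with $f$ non-special. Let $U$ be a connected open set meeting $J(f)$, and $h\colon U\to\PP^k$ a holomorphic map with $h^*T_g=c\,T_f$ for some constant $c>0$. Then there are $a,b\geq1$ with $d^a=(d')^b$ such that the graph of $h$ lies in an irreducible $k$-dimensional algebraic subvariety of $\PP^k\times\PP^k$ which is preperiodic under $f^a\times g^b$.
\end{thm}

Theorem \ref{t:main} yields a Julia--Fatou--Ritt theorem with no condition on the degrees. It also yields a Tits alternative, which for $k=1$ is due to Bell--Huang--Peng--Tucker \cite{BHPT24}.

\begin{cor}\label{c:appl}
Let $f$ be a non-special endomorphism of $\PP^k$.
\begin{enumerate}
\item Every endomorphism commuting with $f$ has a common iterate with $f$.
\item A finitely generated semigroup of endomorphisms containing $f$ either has linear growth or contains a free semigroup on two generators.
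\end{enumerate}
\end{cor}

\begin{rmk}
Special maps have to be excluded in Theorem \ref{t:main}. The Latt\`es maps induced by multiplication by $2$ and by $3$ satisfy (1) but not (3). If $f$ is a homogeneous polynomial map of $\C^k$ extending to $\PP^k$, and $\theta/\pi$ is irrational, then $f$ and $e^{i\theta}f$ satisfy (1) but not (2). We do not classify the pairs with the same measure when $f$ is special and $E(f)\neq\emptyset$. Note also that the hypothesis of Theorem \ref{t:local} is on the Green currents. The corresponding local question for the measures is not addressed here.
\end{rmk}

\subsection{Volume distortion and strategy of the proofs}
In dimension $1$, the proof has two steps.
\begin{enumerate}
\item Unless $f$ is special, $\mu_f$ has only finitely many symmetries at a given scale.
\item Renormalizing $g$ by inverse branches of $f$ produces a sequence of such symmetries. Two of them coincide, and this gives a relation between $f$ and $g$.
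\end{enumerate}
We follow this scheme, with $T_f$ in place of $\mu_f$. The difficulty is Step (1), since inverse branches now turn balls into very eccentric ellipses.

Our starting point is an idea of Bianchi and He \cite{BH24}. Building on \cite{BDM08}, they show that the \emph{volume} of these ellipses can do the work that the diameter does in dimension $1$, because the Jacobian of a contracting inverse branch has controlled distortion. They use this to generalize the Ma\~n\'e--Manning formula. We use it as a source of invariants.

Along a backward orbit converging to a repelling point, the normalized Jacobians of the inverse branches converge to a local holomorphic volume form. Different backward orbits of a point give different forms. We show that $f$ is special as soon as the ratios of these forms are all stationary in a common direction (Proposition \ref{p:special}). In dimension $1$, this is a form of Sullivan's distinction between linear and non-linear repellers \cite{Sul87}.

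On the other hand, an infinite family of symmetries of $T_f$ produces a holomorphic vector field preserving $T_f$. A symmetry fixing a repelling point changes the volume of the ellipses centred there by at most a universal factor. By iteration, its Jacobian at that point has modulus $1$. We deduce that these vector fields supply a common stationary direction. This completes Step (1); see Theorem \ref{t:finite}.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects facts on inverse branches, an algebraicity criterion, and a compactness lemma. The volume forms are studied in Section \ref{s:volume}, and the symmetries of the Green current in Section \ref{s:sym}. The results stated above are proved in Section \ref{s:proofs}.

\section{Definitions and preliminary results}\label{s:prelim}

We first fix notation and recall the standard facts that we use. We then count inverse branches, give a criterion for a local map to be algebraic, and show that symmetries of Green currents form normal families.

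\subsection{Notations}
Throughout, $f$ is an endomorphism of algebraic degree $d$, with critical set $C(f)$ and homogeneous lift $\tilde f$ to $\C^{k+1}$. We write $T,\mu,J,E$ for $T_f,\mu_f,J(f),E(f)$. These objects do not change if $f$ is replaced by an iterate. We denote by $\omega$ and $\omega_1$ the Fubini--Study forms of $\PP^k$ and $\PP^1$. The following facts can be found in \cite{DS10}.

The functions $d^{-n}\log\|\tilde f^n\|$ converge uniformly to a continuous potential $G_f$ of $T$, and $G_f-\log\|\cdot\|$ is bounded. The current $T$ is the only positive closed $(1,1)$-current of mass $1$ with continuous potentials such that $f^*T=dT$. The measure $\mu$ is mixing, satisfies $f^*\mu=d^k\mu$, integrates quasi-psh functions, and gives no mass to locally pluripolar sets. The set $J$ is totally invariant, and the repelling periodic points in $J$ are dense in $J$. For $x\notin E$ we have $d^{-kn}(f^n)^*\delta_x\to\mu$.

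We will often use the following \emph{identity principle}: a meromorphic function on a connected open set which vanishes on a set of positive $\mu$-measure vanishes identically.

Two positive closed $(1,1)$-currents of mass $1$ on $\PP^k$ with continuous potentials coincide if their $k$-th powers coincide \cite{Blo03}. Hence
\begin{equation}\label{eq:calabi}
\mu_f=\mu_g\iff T_f=T_g .
\end{equation}

\subsection{Inverse branches}
An \emph{inverse branch} of $f^n$ on a ball $B$ is a holomorphic map $\phi\colon B\to\PP^k$ with $f^n\circ\phi=\id$. Distinct branches of $f^n$ have disjoint images.

\begin{lem}\label{l:branches}
There is a ball $B_0$ meeting $J$ with the following property. For every open set $U$ meeting $J$ there is $c>0$ such that, for all large $n$, at least $c\,d^{kn}$ inverse branches of $f^n$ on $B_0$ take their values in $U$.
\end{lem}

\begin{proof}
Let $\hat\mu$ be the lift of $\mu$ to the space of orbits $\hat x=(x_n)_{n\in\mathbb Z}$. For $\hat\mu$-almost every $\hat x$, the branches sending $x_0$ to $x_{-n}$ are all defined on a common ball around $x_0$, and the diameters of their images tend to $0$; see \cite{BDM08} and \cite[Theorem 2.1]{BH24}. So there are a ball $B_0$ meeting $J$ and a set $\hat A$ with $\hat\mu(\hat A)>0$ such that, for $\hat x\in\hat A$, we have $x_0\in B_0$, the branches are defined on $B_0$, and the diameters tend to $0$ uniformly on $\hat A$.

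Take an open set $U'\Subset U$ meeting $J$. By mixing, $\hat\mu(\hat A\cap\{x_{-n}\in U'\})\to\hat\mu(\hat A)\mu(U')>0$. For large $n$, the corresponding branches take values in $U$. Each branch $\phi$ accounts for a set of orbits of measure at most $\mu(\phi(B_0))\leq d^{-kn}$.
\end{proof}

\subsection{An algebraicity criterion}
A meromorphic map from a ball of $\PP^k$ to $\PP^N$ is \emph{algebraic} if its graph lies in a $k$-dimensional algebraic subvariety of $\PP^k\times\PP^N$. The use of Siu's theorem in the next proof follows the one-dimensional arguments of \cite{DFG23,JX23}.

\begin{lem}\label{l:alg}
Let $U'\Subset U$ be balls in an affine chart, and $\sigma_n\colon U\to\C^{N+1}$ holomorphic maps such that, for some constant $C$,
\begin{equation}\label{eq:growth}
\sup_U\log\|\sigma_n\|\leq Cd^n\qquad\text{and}\qquad \sup_{U'}\log\|\sigma_n\|\geq-Cd^n .
\end{equation}
Let $s\colon B_0\dashrightarrow\PP^N$ be meromorphic and $c>0$. Assume that, for infinitely many $n$, we have $[\sigma_n]\circ\phi=s$ for at least $c\,d^{kn}$ inverse branches $\phi\colon B_0\to U'$ of $f^n$. Then $s$ is algebraic.
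\end{lem}

\begin{proof}
Pick $y_n\in\overline{U'}$ with $\log\|\sigma_n(y_n)\|\geq-Cd^n$. By the Borel--Cantelli lemma, almost every linear form $\ell_0$ of norm $1$ satisfies $|\ell_0\sigma_n(y_n)|\geq n^{-1}\|\sigma_n(y_n)\|$ for all large $n$. Fix such an $\ell_0$ with $\ell_0(s)\not\equiv0$. Let $\ell$ be any linear form, and set $u_n:=\ell\sigma_n/\ell_0\sigma_n$ and $u:=\ell(s)/\ell_0(s)$. It suffices to prove that $u$ is algebraic.

The psh functions $d^{-n}\log(|\ell_0\sigma_n|^2+|\ell\sigma_n|^2)$ are uniformly bounded above, and bounded below at $y_n$. So they are bounded in $L^1_{\rm loc}(U)$, and $u_n^*\omega_1$ has mass $O(d^n)$ on compact sets. Set $\alpha_n:=(f^n)^*\omega+u_n^*\omega_1$, a semipositive form outside the indeterminacy set of $u_n$. We have $(u_n^*\omega_1)^2=0$ there, and the forms $d^{-n}(f^n)^*\omega$ have uniformly bounded potentials. The Chern--Levine--Nirenberg inequality gives, for every compact $K\subset U$,
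\begin{equation}\label{eq:CLN}
\int_K\alpha_n^i\wedge\omega^{k-i}=O(d^{in}),\qquad 0\leq i\leq k.
\end{equation}

Let $\chi\geq0$ be a test function on $U$ equal to $1$ on $U'$. Define a positive $(1,1)$-current on $\PP^k\times\PP^1$ by
\[
\langle R_n,\psi\rangle:=d^{-kn}\int_U\chi\,(f^n,u_n)^*\psi .
\]
Its mass is bounded by \eqref{eq:CLN}. For a smooth $(2k-1)$-form $\psi$, Stokes' formula on the graph of $u_n$ and the Cauchy--Schwarz inequality give
\[
|\langle R_n,d\psi\rangle|\leq C_\psi\, d^{-kn}\Big(\int i\partial\chi\wedge\bar\partial\chi\wedge\alpha_n^{k-1}\Big)^{1/2}\Big(\int_{\operatorname{supp}\chi}\alpha_n^k\Big)^{1/2}=O(d^{-n/2}).
\]
So every limit of $(R_n)$ is closed. For infinitely many $n$, the current $R_n$ dominates $c$ times the current of integration on the graph of $u$. Some limit therefore has Lelong number at least $c$ along this graph. By the theorems of Siu \cite{Siu74} and Chow, the graph lies in an algebraic hypersurface.
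\end{proof}

\subsection{Compactness of symmetries}
The next lemma uses a lifting trick which goes back to Ueda \cite{Ued94}.

\begin{lem}\label{l:compact}
Let $g$ be an endomorphism, $B$ a ball in an affine chart meeting $J$, and $C\geq1$. The holomorphic maps $h\colon B\to\PP^k$ such that $h^*T_g=c\,T$ for some $c\in[C^{-1},C]$ form a compact set for locally uniform convergence. None of them has identically vanishing Jacobian.
\end{lem}

\begin{proof}
Let $v$ be a bounded continuous potential of $T$ on $B$, and $\tilde h\colon B\to\C^{k+1}\setminus\{0\}$ a lift of $h$. The function $G_g\circ\tilde h-cv$ is pluriharmonic. After multiplying $\tilde h$ by a non-vanishing holomorphic function, we may assume that $G_g\circ\tilde h=cv$. Then $|\log\|\tilde h\||$ is bounded independently of $h$. Montel's theorem applies, and the equation passes to the limit.

If the Jacobian of $h$ vanishes identically, then $(h^*\alpha)^k=0$ for every smooth $(1,1)$-form $\alpha$. Approximating $T_g$ by the forms $(\deg g)^{-n}(g^n)^*\omega$, whose potentials converge uniformly, we get $c^k\mu=(h^*T_g)^k=0$ on $B$. This contradicts $B\cap J\neq\emptyset$.
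\end{proof}

\section{Volume forms along inverse branches}\label{s:volume}

Fix a repelling periodic point $p\in B_0\cap J$. In this section and the next, we replace $f$ by an iterate so that $p$ is fixed. This is harmless, since $f$ is special if one of its iterates is. Set
\[
\cH:=\{x\colon f^n(x)=p\text{ and }Df^n_x\text{ is invertible, for some }n\geq0\}.
\]
By Lemma \ref{l:branches}, $\cH$ is a dense subset of $J$. So a holomorphic germ at a point of $J$ which vanishes on $\cH$ is zero.

Choose an affine chart $\C^k=\PP^k\setminus H$ containing $p$. In this chart, write $dz:=dz_1\wedge\dots\wedge dz_k$ and $j:=\det Df$. A \emph{tail} of $x\in\C^k$ is a sequence $a=(x_n)_{n\geq0}$ with
\[
x_0=x,\qquad f(x_{n+1})=x_n,\qquad x_{n+1}\notin C(f),\qquad x_n\to p .
\]
The inverse branches $\phi_n$ of $f^n$ with $\phi_n(x)=x_n$ are defined on a common neighbourhood of $x$, where they converge to $p$ exponentially fast. Hence the product $\prod_n j(p)/(j\circ\phi_n)$, taken over large $n$, converges uniformly. It follows that
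\[
\rho_a:=\lim_{n\to\infty}j(p)^n\det D\phi_n
\]
is a non-vanishing holomorphic function near $x$. The volume form attached to $a$ is $\rho_a\,dz$. We only need the $1$-form
\[
\theta_a:=d\log\rho_a=\lim_{n\to\infty}d\log\det D\phi_n .
\]
For $y$ near $x$, the sequence $(\phi_n(y))$ is a tail of $y$ with the same form $\theta_a$. Define
\[
V_x:=\{(\xi,t)\in\C^k\times\C\colon t=\theta_a(\xi)\text{ for every tail }a\text{ of }x\}.
\]
Thus $V_x\neq0$ means that all the ratios $\rho_a/\rho_b$ are stationary at $x$ in a common direction. The main result of this section is the following.

\begin{prop}\label{p:special}
If $V_x\neq0$ for every $x\in\cH\cap\C^k$, then $f$ is special.
\end{prop}

We assume the hypothesis of Proposition \ref{p:special} for the rest of the section.

\subsection{Proof of Proposition \ref{p:special}: the spaces $V_x$ depend rationally on $x$}
Set
\[
P:=E\cup\bigcup_{n\geq0}f^n\big(H\cup f(C(f))\big).
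\]
Then $\mu(P)=0$. If $x\notin P$, its iterated preimages avoid $P\cup C(f)$ and accumulate at $p$, so $x$ has a tail. Consider the rational matrix $M$ given by
\[
M(x)(\xi,t):=\big(Df_x\xi,\ t-d\log j_x(\xi)\big),
\]
and set $M_n:=(M\circ f^{n-1})\cdots M$. Suppose that $f(x)\notin P$. Adding $f(x)$ at the beginning of a tail $a$ of $x$ gives a tail $a'$ of $f(x)$, and the chain rule gives $f^*\theta_{a'}=\theta_a-d\log j$. Therefore
\begin{equation}\label{eq:incl}
V_{f(x)}\subseteq M(x)V_x .
\end{equation}

\begin{lem}\label{l:rational}
There are $r\geq1$ and a rational map $s$ from $\PP^k$ to the Grassmannian of $r$-planes in $\C^k\times\C$ such that $s\circ f=Ms$ and $(0,1)\notin s(x)$ for general $x$.
\end{lem}

\begin{proof}
Let $r$ be the minimum of $\dim V_x$ over $J\setminus P$, attained at $x_0$. Choose $k+1-r$ tails of $x_0$ whose equations $t=\theta_a(\xi)$ are independent. They define a holomorphic family of $r$-planes $s(x)\supseteq V_x$ on a small ball $W$ centred at $x_0$, and $(0,1)\notin s(x)$. Since $W$ meets $\cH$, we have $r\geq1$. By minimality, $s(x)=V_x$ on $W\cap J\setminus P$. Every point of $J\setminus P$ has an iterated preimage in $W$. So \eqref{eq:incl} shows that $\dim V_x=r$ on $J\setminus P$, and that
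\begin{equation}\label{eq:inv}
V_{f^n(y)}=M_n(y)V_y\qquad\text{whenever }f^n(y)\in J\setminus P .
\end{equation}

\smallskip
We first show that $s$ is algebraic. Embed the Grassmannian in $\PP^N$ by Pl\"ucker coordinates. Shrinking $W$, take a lift $\sigma\colon W\to\C^{N+1}$ of $s$ with $\log\|\sigma\|$ bounded. Let $A$ be a matrix of homogeneous polynomials of the same degree on $\C^{k+1}$ which is proportional to $\bigwedge^rM$. For $x\in W$ and $z=(1,x)$, set
\[
\sigma_n(x):=A(\tilde f^{n-1}z)\cdots A(z)\,\sigma(x),
\]
so that $[\sigma_n]=M_ns$. Fix a ball $W'\Subset W$ centred at $x_0$. Since $|\log\|\tilde f^iz\||=O(d^i)$, the first bound in \eqref{eq:growth} holds on $W$. Cramer's rule gives
\[
\log\|\sigma_n(x)\|\geq-Cd^n+\sum_{i<n}\psi(f^i(x)),\qquad\text{where }\psi([z]):=\log|\det A(z/\|z\|)|.
\]
The function $\psi$ is quasi-psh, hence $\mu$-integrable. Integrating over $W'$ against the invariant measure $\mu$ gives the second bound in \eqref{eq:growth}.

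For every inverse branch $\phi\colon B_0\to W'$ of $f^n$, the map $[\sigma_n]\circ\phi$ equals $V$ almost everywhere on $B_0$, by \eqref{eq:inv}. By the identity principle, it depends neither on $\phi$ nor on $n$. It is algebraic by Lemmas \ref{l:branches} and \ref{l:alg}. Hence so is $s$.

\smallskip
Let $Z\subset\PP^k\times\PP^N$ be the Zariski closure of the graph of $s$, and $\delta$ the degree of $Z\to\PP^k$. Set $\hat f(x,v):=(f(x),M(x)v)$. For all large $n$, mixing gives $\mu(W\cap f^{-n}W)>0$. By \eqref{eq:inv} and the identity principle, $\hat f^n(Z)=Z$. Hence $\hat f(Z)=Z$. It remains to prove that $\delta=1$.

The map $\hat f|_Z$ sends a general fibre of $Z\to\PP^k$ bijectively onto another fibre. It has the same dynamical degrees as $f$ \cite{DN11}, so its topological degree exceeds the other ones. By Guedj's theorem \cite{Gue05}, applied on a desingularization of $Z$, the preimages of all points outside a pluripolar set equidistribute towards one and the same probability measure $\mu_Z$.

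Take a ball $W_1\subset W$ meeting $J$ over which $Z$ is a disjoint union of $\delta$ smooth sheets, and a $\mu$-generic point $x\in W$. The $n$-th preimages of the $\delta$ points over $x$ together fill the fibres over $f^{-n}(x)$. So $\mu_Z$ gives mass $\mu(W_1)/\delta>0$ to each sheet. But by \eqref{eq:inv}, the preimages of $(x,V_x)$ are of the form $(y,V_y)$, and those over $W_1$ all lie on the graph of $s$. Therefore $\delta=1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:special}: construction of a pluricanonical form}
By Lemma \ref{l:rational}, $s(x)$ is generically the graph of a linear form on an $r$-dimensional subspace of $T_x\PP^k$. We obtain a saturated coherent subsheaf $\cF\subseteq T\PP^k$ of rank $r$ and a rational section $\theta$ of its dual $\cF^\vee$. At general points,
\[
Df(\cF)=\cF\qquad\text{and}\qquad\theta(Df\,\xi)=\theta(\xi)-\xi(\log j)\quad\text{for }\xi\in\cF .
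\]
We will not need $\cF$ to be integrable. Define a rational connection on $K_{\PP^k}$ along $\cF$ by $\nabla_\xi(u\,dz):=(\xi u-u\,\theta(\xi))\,dz$. The last identity means that
\begin{equation}\label{eq:nabla}
\nabla_\xi(f^*\eta)=f^*(\nabla_{Df\,\xi}\,\eta)
\end{equation}
for every meromorphic $k$-form $\eta$. We call a prime divisor $D$ \emph{tangent} if $\cF\subseteq TD$ at general points of $D$, and \emph{transverse} otherwise.

\begin{lem}\label{l:ram}
Let $D'$ be a prime divisor, $D:=f^n(D')$, and $e$ the ramification index of $f^n$ along $D'$.
\begin{enumerate}
\item $D'$ is tangent if and only if $D$ is tangent.
\item If $D$ is transverse and $\nabla$ has no pole along $D'$, then $e$ depends only on $D$, and not on $n$ or $D'$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix coordinates $(w,y)\in\C\times\C^{k-1}$ near a general point of $D=\{w=0\}$. Near a preimage in $D'$, there are coordinates $(t,y)$ in which $f^n(t,y)=(t^e,y)$.

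If $D$ is tangent, $\cF$ has a frame of vector fields $w\alpha_i\partial_w+\beta_i\cdot\partial_y$ with the $\beta_i$ independent. Their lifts $e^{-1}t\alpha_i\partial_t+\beta_i\cdot\partial_y$ form a frame of $\cF$ tangent to $D'$. If $D$ is transverse, $\cF$ has a local section $\xi=\partial_w+\beta\cdot\partial_y$. Its lift, multiplied by $et^{e-1}$, is the section $\xi'=\partial_t+et^{e-1}\beta\cdot\partial_y$ of $\cF$, which is transverse to $D'$. This proves (1).

Write $\nabla_\xi(dw\wedge dy)=\alpha\,dw\wedge dy$. The pull-back of $dw\wedge dy$ is $et^{e-1}dt\wedge dy$. If $\nabla$ has no pole along $D'$, then \eqref{eq:nabla} applied to $\xi'$ gives
\[
et^{e-1}\,\alpha\circ f^n=(e-1)/t+O(1).
\]
So $w\alpha$ tends to $1-1/e$ along $D$. This proves (2).
\end{proof}

Let $\cG$ be the multiplicative group of non-zero rational functions on $\PP^k$ whose zeros and poles are all tangent. By Lemma \ref{l:ram} (1), we have $f^*\cG\subseteq\cG$.

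\begin{lem}\label{l:form}
There is a non-zero rational pluricanonical form $\Omega$ with $f^*\Omega/\Omega\in\cG$.
\end{lem}

\begin{proof}
We assign weights to divisors as in the construction of Thurston's orbifold. Let $\Sigma$ be the finite set of transverse prime divisors along which $\nabla$ has a pole. Let $D$ be transverse. If $D=f^n(D')$ for some $n\geq0$ and $D'\notin\Sigma$, let $\nu_D$ be the index given by Lemma \ref{l:ram} (2). Otherwise set $\nu_D:=\infty$. Note that $\nu_D=1$ for $D\notin\Sigma$.

The set of divisors of infinite weight is finite, and contains all components of the preimages of its elements. It is therefore also forward invariant. Denoting by $e_D$ the ramification index of $f$ along $D$, we get $\nu_{f(D)}=e_D\,\nu_D$ for every transverse $D$. Set $\Delta:=\sum_{D\in\Sigma}(1-1/\nu_D)D$, and let $\Ram$ be the ramification divisor of $f$. The coefficient of a transverse $D$ in $\Ram+\Delta-f^*\Delta$ is
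\[
(e_D-1)+(1-1/\nu_D)-e_D(1-1/\nu_{f(D)})=0 .
\]

If there is no tangent divisor, then $\Ram+\Delta=f^*\Delta$. Since $\deg\Ram=(k+1)(d-1)$, this gives $\deg\Delta=k+1$, and we set $\Delta':=\Delta$. If there is a tangent divisor $D_0$, we set $\Delta':=\Delta+bD_0$, with $b\in\Q$ chosen so that $\deg\Delta'=k+1$. In both cases, for a suitable $m\geq1$, there is a rational section $\Omega$ of $K_{\PP^k}^{\otimes m}$ with divisor $-m\Delta'$. The divisor of $f^*\Omega/\Omega$ is $m(\Ram+\Delta'-f^*\Delta')$, which has only tangent components.
\end{proof}

\subsection{Proof of Proposition \ref{p:special}: descent of the Jacobian}
Let $K$ be the field of rational functions $u$ on $\PP^k$ such that $du$ vanishes on $\cF$. It satisfies $f^*K\subseteq K$ and $K^*\subseteq\cG$. It is algebraically closed in $\C(\PP^k)$ and has transcendence degree at most $k-r$. Choose a smooth projective variety $Y$ with $\C(Y)=K$. We obtain a dominant rational map $\pi\colon\PP^k\dashrightarrow Y$ with irreducible general fibres, and a dominant rational self-map $\check f$ of $Y$ with $\pi\circ f=\check f\circ\pi$. We have $\dim Y<k$.

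The first half of the next lemma is the argument of Darboux, Jouanolou, and Ghys \cite{Ghy00}.

\begin{lem}\label{l:darboux}
The group $\cG/K^*$ is free abelian of finite rank, and $u\mapsto (u\circ f)/u$ induces an injective endomorphism of it.
\end{lem}

\begin{proof}
For $u\in\cG$, the restriction of $d\log u$ to $\cF$ has no pole in codimension $1$. It is thus an element of the finite-dimensional space $H^0(\PP^k,\cF^\vee)$. Hence there are $u_1,\dots,u_a\in\cG$ such that, for each $u\in\cG$, a closed $1$-form
\[
\eta_u=d\log u-\sum_i\lambda_i(u)\,d\log u_i,\qquad\lambda_i(u)\in\C,
\]
vanishes on $\cF$. Among the $\eta_u$, choose a maximal family $\eta_1,\dots,\eta_b$ which is independent over $\C(\PP^k)$, and write $\eta_u=\sum v_i\eta_i$. Then $\sum dv_i\wedge\eta_i=0$. Contracting with $\xi\in\cF$ gives $\sum\xi(v_i)\eta_i=0$, so that $v_i\in K$.

Let $X\to\PP^k$ be a smooth birational model on which $\pi$ is a morphism. Call a prime divisor of $X$ \emph{horizontal} if it dominates $Y$. The $v_i$ have no horizontal poles. So each horizontal zero or pole of $u$ is a pole of one of the forms $d\log u_i$ or $\eta_i$. Taking the horizontal part of the divisor therefore maps $\cG$ to a free abelian group of finite rank. A function in the kernel is constant on general fibres, so the kernel is $K^*$. This proves the first assertion.

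Suppose that $u\circ f=vu$ with $v\in K^*$ and $u\notin K$. Let $Z_y\subseteq\PP^k$ be the closure of a general fibre of $\pi$. Let $\delta(u,y)$ be the degree of the polar divisor of $u$ on the normalization of $Z_y$, divided by $\deg Z_y$. For general $y$, this is a constant $\delta>0$. The map $f$ sends $Z_y$ onto $Z_{\check f(y)}$, and $f^*\mathcal O(1)=\mathcal O(d)$. So the projection formula gives $\delta(u\circ f,y)=d\,\delta(u,\check f(y))=d\delta$. Since $v$ is constant on $Z_y$, we also have $\delta(u\circ f,y)=\delta$. This is a contradiction.
\end{proof}

Take $\Omega$ as in Lemma \ref{l:form}, and set $c_0:=f^*\Omega/\Omega$. The endomorphism in Lemma \ref{l:darboux} has finite cokernel. So there are $l\geq1$ and $u\in\cG$ with $c_0^l\,(u\circ f)/u\in K^*$. The form $\Omega':=u\,\Omega^{\otimes l}$ then satisfies $f^*\Omega'/\Omega'\in K$. Hence $f$ is special, and Proposition \ref{p:special} is proved.

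\section{Local symmetries of the Green current}\label{s:sym}

We keep the notation $p$, $\cH$, $\theta_a$, $V_x$ of Section \ref{s:volume}. The goal of this section is the following counterpart of Levin's finiteness theorem.

\begin{thm}\label{t:finite}
Assume that $f$ is not special. Let $g$ be an endomorphism, $B$ a connected open set meeting $J$, and $C\geq1$. Then only finitely many holomorphic maps $h\colon B\to\PP^k$ satisfy $h^*T_g=c\,T$ for some $c\in[C^{-1},C]$.
\end{thm}

For a holomorphic vector field $\xi$, let $L_\xi$ be the Lie derivative along the real field $\xi+\bar\xi$. For $x\in J$, let $\fg_x$ be the real Lie algebra of germs at $x$ of holomorphic vector fields with $L_\xi T=0$. These are the germs whose real flow preserves $T$. If $Df^n_x$ is invertible, then $f^n$ identifies $\fg_x$ with $\fg_{f^n(x)}$, because $(f^n)^*T=d^nT$. In particular, $\fg_x$ is identified with $\fg_p$ for every $x\in\cH$.

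Theorem \ref{t:finite} follows from Proposition \ref{p:special} and from Propositions \ref{p:field} and \ref{p:direction} below.

\subsection{From maps to vector fields}
Producing a flow from maps close to the identity and a contraction is a standard device for pseudogroups; see for instance \cite{LR03}.

\begin{prop}\label{p:field}
If the set of maps in Theorem \ref{t:finite} is infinite, then $\fg_p\neq0$.
\end{prop}

\begin{proof}
We may assume that $B$ is a ball in an affine chart. By Lemma \ref{l:compact}, a sequence of distinct maps of the set converges to a map $h_\infty$ of the set, and $h_\infty$ is locally invertible at some repelling periodic point $z\in B\cap J$. Composing with the local inverse of $h_\infty$, we get maps $h_n\neq\id$ which converge to $\id$ near $z$ and multiply $T$ by constants.

Let $q$ be the period of $z$, and $\phi$ the inverse branch of $f^q$ fixing $z$. Choose a Hermitian norm for which $\phi$ is a strict contraction near $z$, and small balls $B_1\Subset B_2$ centred at $z$ with $\phi(B_2)\subset B_1$. Set
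\[
|h|:=\sup_{B_1}\|h-\id\|\qquad\text{and}\qquad Rh:=f^q\circ h\circ\phi .
\]
There is a constant $L$ such that, when $|h|$ is small, $Rh$ is defined on $B_2$ and
\begin{equation}\label{eq:R}
\sup_{B_2}\|Rh-\id\|\leq L\,|h| .
\end{equation}
If $h$ multiplies $T$ by a constant, then so does $Rh$.

We claim that there are maps $\gamma_i\neq\id$ which multiply $T$ by constants and satisfy
\begin{equation}\label{eq:doubling}
|\gamma_i|\to0\qquad\text{and}\qquad\sup_{B_2}\|\gamma_i-\id\|=O(|\gamma_i|).
\end{equation}
Suppose first that, for all large $n$, there is $l\geq1$ with $|R^lh_n|\geq|R^{l-1}h_n|/2$. For the first such $l$, we have $|R^{l-1}h_n|\leq|h_n|$. By \eqref{eq:R}, the maps $R^lh_n$ satisfy \eqref{eq:doubling}.

Otherwise, some $h=h_n$, with $|h|$ small, satisfies $|R^lh|<|R^{l-1}h|/2$ for all $l\geq1$. Since $h\circ\phi^l=\phi^l\circ R^lh$ and $\phi$ is a contraction, we have $|R^lh|\geq\sup_{\phi^l(B_1)}\|h-\id\|$. The set $\phi^l(B_1)$ contains a ball centred at $z$ whose radius decays only exponentially in $l$, and $h-\id$ has finite order at $z$. So $|R^lh|\geq\delta^l$ for some $\delta>0$ and all large $l$. Hence $|R^lh|\geq(\delta/2)|R^{l-1}h|$ for infinitely many $l$, and these maps $R^lh$ satisfy \eqref{eq:doubling}. The claim is proved.

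By Montel's theorem, a subsequence of $(\gamma_i-\id)/|\gamma_i|$ converges on $B_2$ to a holomorphic vector field $\xi$, with $\sup_{B_1}\|\xi\|=1$. Testing against smooth forms, we see that $(\gamma_i^*T-T)/|\gamma_i|\to L_\xi T$ on $B_1$. Each term is a real multiple of $T$. Therefore $L_\xi T=\kappa T$ for some $\kappa\in\R$.

Take a repelling periodic point $z'\in B_1\cap J$, of period $q'$, with $\xi(z')\neq0$. The germ $\xi':=(f^{q'})^*\xi$ at $z'$ also satisfies $L_{\xi'}T=\kappa T$, so $\xi'-\xi\in\fg_{z'}$. It does not vanish at $z'$, because $1$ is not an eigenvalue of $Df^{q'}_{z'}$. Hence $\fg_x\neq0$ for the points $x\in\cH$ near $z'$, and so $\fg_p\neq0$.
\end{proof}

\subsection{From vector fields to volume forms}
For $x\in\cH$, set $\fg(x):=\{\xi(x)\colon\xi\in\fg_x\}$, a real subspace of $T_x\PP^k$. Its dimension does not depend on $x\in\cH$, nor does the property of containing a complex line. Fix $\zeta_1,\dots,\zeta_\rho\in\fg_p$ whose values at $p$ form a real basis of $\fg(p)$. Their values then form a real basis of $\fg(x)$ for every $x\in\cH$ close to $p$.

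Let $\dv$ denote the holomorphic divergence with respect to $dz$. At a zero $x$ of $\eta$, the number $\dv\eta(x)$ is the trace of $D\eta_x$, which does not depend on coordinates. So the real subspace
\[
\tau:=\{\dv\eta(x)\colon\eta\in\fg_x,\ \eta(x)=0\}\subseteq\C
\]
is the same for all $x\in\cH$.

\begin{lem}\label{l:unimodular}
We have $\tau\subseteq i\R$. If $\fg(p)$ contains no complex line, then $\tau=0$.
\end{lem}

\begin{proof}
Take $\eta\in\fg_p$ with $\eta(p)=0$. Its flow $h_t$ is defined as a germ at $p$ for all $t\in\R$. It preserves $T$, and its Jacobian at $p$ is $\exp(t\dv\eta(p))$. Let $\phi$ be the inverse branch of $f$ fixing $p$, on a small ball $B$. For each $t$ and for $n$ large depending on $t$, the map $f^n\circ h_t\circ\phi^n$ is defined on $B$. It preserves $T$, fixes $p$, and has the same Jacobian at $p$ as $h_t$. By Lemma \ref{l:compact}, this Jacobian is bounded independently of $t\in\R$. So $\dv\eta(p)\in i\R$.

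Assume now that $\fg(p)$ contains no complex line. Then the $\zeta_i(p)$ are independent over $\C$. The germ $\eta\wedge\zeta_1\wedge\dots\wedge\zeta_\rho$ vanishes on $\cH$, hence identically. So $\eta=\sum u_i\zeta_i$, with $u_i$ holomorphic and $u_i(p)=0$. It follows that the image of $D\eta_p$ lies in the complex span of the $\zeta_i(p)$. Moreover, $D\eta_p\,\zeta_i(p)=[\zeta_i,\eta](p)$ belongs to $\fg(p)$. So the matrix of $D\eta_p$ on this span is real in the basis $(\zeta_i(p))$. Its trace $\dv\eta(p)$ is both real and purely imaginary, hence zero.
\end{proof}

\begin{prop}\label{p:direction}
If $\fg_p\neq0$, then $V_x\neq0$ for every $x\in\cH\cap\C^k$.
\end{prop}

\begin{proof}
We have $\fg(p)\neq0$. Otherwise every element of $\fg_p$ would vanish on $\cH$, and would be zero.

Take $x\in\cH\cap\C^k$, a germ $\xi\in\fg_x$, and a tail $a=(x_n)$ of $x$ with inverse branches $\phi_n$. Then $x_n\in\cH$ and $\xi_n:=(\phi_n)_*\xi\in\fg_{x_n}$. By the change of variables formula,
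\[
\dv\xi_n(x_n)=\dv\xi(x)+(d\log\det D\phi_n)(\xi(x))\ \longrightarrow\ \dv\xi(x)+\theta_a(\xi(x)).
\]
For large $n$, write $\xi_n(x_n)=\sum_it_{n,i}\,\zeta_i(x_n)$ with $t_{n,i}\in\R$. Since $D\phi_n\to0$, we have $t_{n,i}\to0$. The field $\xi_n-\sum_i t_{n,i}\zeta_i$ belongs to $\fg_{x_n}$ and vanishes at $x_n$, so its divergence at $x_n$ lies in $\tau$. In the limit, $\dv\xi(x)+\theta_a(\xi(x))\in\tau$. Hence, for any two tails $a$ and $b$ of $x$,
\[
(\theta_a-\theta_b)(\fg(x))\subseteq\tau .
\]

If $\fg(x)$ contains a complex line, the image of that line under $\theta_a-\theta_b$ is a complex subspace of $i\R$, and is zero. Otherwise $\tau=0$ by Lemma \ref{l:unimodular}, and $\theta_a-\theta_b$ vanishes on $\fg(x)\neq0$. In both cases all the $\theta_a$ agree on some non-zero vector, that is, $V_x\neq0$.
\end{proof}

This completes the proof of Theorem \ref{t:finite}.

\section{Proofs of Theorems \ref{t:main}, \ref{t:empty}, and \ref{t:local}}\label{s:proofs}

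From now on, $f$ is again the original map rather than an iterate. The algebraic degree of $g$ is denoted by $d'$.

\subsection{Proof of Theorem \ref{t:main}}
Assume (3). By induction, $F\circ G^l=F^{l+1}$ and $G\circ F^l=G^{l+1}$ for all $l\geq1$, which gives (2). The implication (2)$\Rightarrow$(1) holds for all pairs of endomorphisms by \cite{YZ}.

Assume (1). By \eqref{eq:calabi}, we have $T_g=T$. Let $z\in J$ be a repelling periodic point of $g$, of period $q$. Let $\psi\colon B\to B$ be the inverse branch of $g^q$ fixing $z$, on a suitable neighbourhood $B$ of $z$. For $l\geq1$, let $n(l)$ be the integer with $1\leq d^{n(l)}(d')^{-ql}<d$. The maps $f^{n(l)}\circ\psi^l$ multiply $T$ by constants in $[1,d)$. By Theorem \ref{t:finite}, two of them coincide, say for $l<l'$. By analytic continuation,
\[
f^{n(l)}\circ g^{q(l'-l)}=f^{n(l')} .
\]
We thus have a relation $f^n\circ g^b=f^{n+a}$ with $a,b\geq1$ and $d^a=(d')^b$.

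The conclusion of Theorem \ref{t:finite} for self-symmetries involves only $T$. So the same argument, with $f$ and $g$ exchanged, gives a relation $g^{n_1}\circ f^{a_1}=g^{n_1+b_1}$ with $d^{a_1}=(d')^{b_1}$. In particular, $ba_1=ab_1$. Iterating the two relations, we see that $F:=f^{Naa_1}$ and $G:=g^{Nba_1}$ satisfy \eqref{eq:LP} for every large $N$. This proves (3).

For the last assertion, let $\phi$ be the local inverse branch of an iterate $f^q$ at a repelling periodic point in $J$. To each $g$ with $T_g=T$ associate the integer $l(g)\geq0$ such that $1\leq d'd^{-ql(g)}<d^q$. By Theorem \ref{t:finite}, the maps $g\circ\phi^{l(g)}$ form a finite set. For each element of this set, choose a map $g_i$ representing it with $l(g_i)$ minimal. If $g$ represents the same element, then $g=g_i\circ f^{q(l(g)-l(g_i))}$. \qed

\begin{proof}[Proof of Corollary \ref{c:appl}]
(1) If $g$ commutes with $f$, the current $S:=g^*T/d'$ has mass $1$ and continuous potentials, and $f^*S=dS$. So $S=T$, and hence $T_g=T$. Theorem \ref{t:main} gives iterates with $G\circ F=F\circ G=F\circ F$. Since $F$ is surjective, $G=F$.

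(2) Two endomorphisms with different sets of preperiodic points generate a semigroup containing a free semigroup on two generators \cite{BHPT24}. So we may assume that all elements of the semigroup have the same preperiodic points as $f$. By Theorem \ref{t:main}, they are of the form $g_i\circ f^n$. A word of length at most $l$ has degree at most $D^l$, for some constant $D$. Hence it has this form with $n=O(l)$, and there are $O(l)$ such maps.
\end{proof}

\subsection{Proof of Theorem \ref{t:empty}}
Assume that $f$ is special and $E=\emptyset$. Let $q,m,\pi,Y,\Omega,c$ be as in Definition \ref{d:special}, and set $F:=f^q$.

Suppose that $\dim Y>0$. Let $D$ be the divisor of zeros of a non-constant function in $\pi^*\C(Y)$. Near a point of $J$ at which $\pi$ is a holomorphic submersion, all the divisors $(F^n)^*D$ are pulled back from $Y$. Since $E=\emptyset$, the normalized pull-backs of every hypersurface converge to $T$ \cite[Theorem 1.1]{DS08}. So $T$ has a local potential depending on fewer than $k$ variables. Then $T^k=0$ near this point of $J$, a contradiction.

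So $Y$ is a point and $c$ is a constant. The measure $\nu:=|\Omega|^{2/m}$ satisfies $F^*\nu=|c|^{2/m}\nu$. The set of points at which $\nu$ is not locally finite is backward invariant and lies in the polar set of $\Omega$. It is empty, since the preimages of every point equidistribute towards $\mu$. So $\nu$ is finite, and comparing masses gives $|c|^{2/m}=d^{qk}$. Hence
\[
\nu=d^{-qkn}(F^n)^*\nu\longrightarrow\nu(\PP^k)\,\mu .
\]
Thus $\mu$ is absolutely continuous, and $f$ is a Latt\`es map by the theorem of Berteloot--Dupont \cite{BD05}.

\medskip
By Theorem \ref{t:main} and \cite{YZ}, it remains to prove that $\mu_g=\mu_f$ implies $\Prep(g)=\Prep(f)$ when $f$ is a Latt\`es map. In this case there is a quotient map $\sigma\colon\C^k\to\C^k/\Gamma\simeq\PP^k$, where $\Gamma$ is a complex crystallographic group, and $\sigma^*T$ is a constant K\"ahler form \cite{BL01}. Let $\Lambda$ be the lattice of translations in $\Gamma$, set $\Lambda_\Q:=\Lambda\otimes\Q$, and define
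\[
Q:=\{z\in\C^k\colon\gamma z-z\in\Lambda_\Q\text{ for all }\gamma\in\Gamma\}.
\]
This set contains the barycentre of the images of any point under representatives of $\Gamma/\Lambda$. The finite group of linear parts of $\Gamma$ fixes no non-zero vector, since $\PP^k$ has no holomorphic $1$-form. Averaging over this group shows that two points of $Q$ differ by an element of $\Lambda_\Q$. So $Q$ is a single coset of $\Lambda_\Q$.

Let $g$ satisfy $T_g=T$. A local lift $A$ of $g$ through $\sigma$ multiplies $\sigma^*T$ by $d'$. It is therefore an expanding affine similarity, and $\sigma\circ A=g\circ\sigma$ on $\C^k$. It follows that $A\Gamma A^{-1}\subseteq\Gamma$. Hence the linear part of $A$ maps $\Lambda$ into itself, and $A^{-1}(Q)\subseteq Q$. So $A(Q)=Q$, and the preperiodic points of $A$ on $\C^k/\Lambda$ are exactly the points of $Q/\Lambda$. Since $\C^k/\Lambda\to\PP^k$ is finite, we get $\Prep(g)=\sigma(Q)$. This applies to $f$ as well, so $\Prep(g)=\Prep(f)$. \qed

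\subsection{Proof of Theorem \ref{t:local}}
By analytic continuation, we may shrink $U$. So we assume that $U$ is a ball in an affine chart, centred on $J$, on which $h$ has a lift $\tilde h$ with $\log\|\tilde h\|$ bounded. Let $U'\Subset U$ be a concentric ball, and $m(n)$ the integer with $1\leq(d')^{m(n)}d^{-n}<d'$. For an inverse branch $\phi\colon B_0\to U'$ of $f^n$, the map $h_\phi:=g^{m(n)}\circ h\circ\phi$ satisfies
\[
h_\phi^*T_g=c\,(d')^{m(n)}d^{-n}\,T .
\]
By Theorem \ref{t:finite}, the maps $h_\phi$ form a finite set. By Lemma \ref{l:branches}, there are $c'>0$ and a map $h_0$ such that, for infinitely many $n$, we have $h_\phi=h_0$ for at least $c'd^{kn}$ branches of $f^n$. The maps $\sigma_n:=\tilde g^{m(n)}\circ\tilde h$ satisfy \eqref{eq:growth}. So $h_0$ is algebraic, by Lemma \ref{l:alg}.

Let $Z$ and $Z_0$ be the Zariski closures of the graphs of $h$ and $h_0$. Both are irreducible, and $\dim Z_0=k$. For each $n$ as above, the finite map $f^n\times g^{m(n)}$ sends an open piece of the graph of $h$ onto the graph of $h_0$. So $\dim Z=k$ and $(f^n\times g^{m(n)})(Z)=Z_0$.

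Take two such integers $n<n'$, and set $a:=n'-n$ and $b:=m(n')-m(n)$. Comparing the two expressions for $h_0^*T_g$ gives $d^a=(d')^b$, and we have $(f^a\times g^b)(Z_0)=Z_0$. All the iterated images of $Z$ under $f^a\times g^b$ are then irreducible components of $(f^n\times g^{m(n)})^{-1}(Z_0)$. There are finitely many of these, so $Z$ is preperiodic. \qed

\end{document}
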